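\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{icorollary}[itheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*,label=\textup{(\roman*)}}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
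\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\KC}{\mathrm{KK}^{\mathcal{C}}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Cyl}{\mathrm{Cyl}}

\title[Strongly outer actions of fusion categories]{Classification of strongly outer actions of fusion categories on stably finite C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to cocycle conjugacy, the strongly outer actions of a unitary fusion category on unital, simple, separable, nuclear, stably finite, $\cZ$-stable C$^*$-algebras in the UCT class. The invariant consists of equivariant KK-theory, the action of the fusion ring on traces, and the ordinary pairing of $K_0$ with traces. The Rokhlin property is not assumed and the trace simplex is arbitrary. As special cases we obtain C$^*$-analogues of the Connes--Jones classification of finite group kernels and of Popa's classification of finite depth subfactors. If the lifting obstruction of a $G$-kernel is non-trivial on every subgroup of prime order, then strong outerness is automatic, so all such $G$-kernels are classified.
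\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The finite symmetries of the hyperfinite II$_1$ factor $\cR$ are determined by algebraic data. Connes and Jones showed that an injective homomorphism from a finite group $G$ to $\Out(\cR)$ is determined up to conjugacy by its lifting obstruction in $H^3(G,\bT)$ \cite{Co77,Jo80}. Popa showed that a finite depth subfactor of $\cR$ is determined by its standard invariant \cite{Po90,Po94}. Both theorems express that a unitary fusion category has only one outer action on $\cR$.

On simple nuclear C$^*$-algebras, K-theory obstructs both existence \cite{EG23,Iz23} and uniqueness of such symmetries. For genuine group actions there is now a general theory. Izumi classified finite group actions with the Rokhlin property \cite{Iz04}, and Gabe and Szab\'o classified amenable outer actions on Kirchberg algebras by equivariant KK-theory \cite{GS24}. Very recently, Gardella obtained a stably finite counterpart for amenable, strongly outer actions of groups with the Haagerup property \cite{Ga26}.

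Much less is known for \emph{$G$-kernels} $G\to\Out(A)$ with non-trivial obstruction, and for actions of fusion categories. Gir\'on Pacheco and Szab\'o \cite{GPS26} classified anomalous actions of finite groups that have the Rokhlin property. They also showed that this property forces the K-groups to be completely cohomologically trivial. This excludes many simple examples, such as the $\bZ/6$-kernel on $M_{2^\infty}\otimes\cZ$ obtained from an anomalous $\bZ/2$-kernel on the first factor and a $\bZ/3$-action on the second. For fusion categories, Chen, Hern\'andez Palomares and Jones classified inductive limits of actions on finite-dimensional algebras \cite{CHJ24}. With a general classification in view, Arano, Kitamura and Kubota introduced an equivariant Kasparov theory $\KC$ \cite{AKK24}, and Gir\'on Pacheco, Kitamura and Neagu proved its stable uniqueness theorem \cite{GKN24}.

In this paper we prove such a classification in the stably finite case. We call a C$^*$-algebra \emph{finite classifiable} if it is unital, simple, separable, nuclear and $\cZ$-stable, has a trace, and satisfies the UCT. An action of a unitary fusion category $\cC$ is \emph{strongly outer} if no tracial completion of the bimodule of a non-trivial simple object contains a non-zero central vector. For groups this is the usual notion. If the trace is unique, it says that the induced action on $\cR$ is outer.

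\begin{itheorem}\label{thmA}
Let $\cC$ be a unitary fusion category, and let $A$ and $B$ be finite classifiable C$^*$-algebras with strongly outer actions of $\cC$. The actions are cocycle conjugate if and only if there are
\begin{enumerate}
\item an invertible element $\kappa\in\KC(A,B)$ with $\kappa_*[1_A]=[1_B]$, and
\item an equivariant affine homeomorphism $\gamma\colon T(B)\to T(A)$
\end{enumerate}
such that $\langle\kappa_*x,\tau\rangle=\langle x,\gamma(\tau)\rangle$ for all $x\in K_0(A)$ and $\tau\in T(B)$. The cocycle conjugacy can be chosen to induce $\kappa_*$ on K-theory and $\gamma$ on traces.
\end{itheorem}

We call $(\kappa,\gamma)$ a \emph{$\KC T$-equivalence}. For genuine actions of a finite group, Theorem \ref{thmA} gives the corresponding case of \cite[Theorem A]{Ga26}, with the ordinary pairing in place of the compatibility condition in $\KK^G$ used there. An anomalous action with anomaly $\omega$ is an action of $\Hilb(G,\omega)$, so we can remove the Rokhlin property from the stably finite classification in \cite{GPS26} by passing to the finer invariant.

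\begin{icorollary}\label{corB}
Let $G$ be a finite group. Two strongly outer $G$-kernels on finite classifiable C$^*$-algebras are conjugate if and only if they lift to anomalous actions with a common anomaly $\omega$ that are $\KK^{\Hilb(G,\omega)}T$-equivalent. Strong outerness is automatic if the lifting obstruction is non-trivial on every subgroup of prime order.
\end{icorollary}

We also obtain an analogue of Popa's theorem. The terminology is recalled in Section \ref{sec:class}.

\begin{icorollary}\label{corC}
Let $A\subset\widetilde A$ and $B\subset\widetilde B$ be strongly outer irreducible inclusions of finite index and finite depth, with $A$ and $B$ finite classifiable. They are isomorphic if and only if their standard invariants can be identified in such a way that $A$ and $B$ become $\KC T$-equivalent, where $\cC$ is the associated fusion category.
\end{icorollary}

Under a bootstrap hypothesis the invariant sometimes reduces to the Elliott invariant with its action of the fusion ring; see Corollary \ref{cor:Ktheory}. We do not treat infinite tensor categories or algebras without traces.

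The architecture of the proof comes from the trace-kernel approach to classification \cite{CGSTW}, as does that of \cite{Ga26}. We classify maps into the uniform tracial sequence algebra $B^\infty$, lift them to the norm sequence algebra $B_\infty$, and descend to $B$. The last step follows Schafhauser's proof of KK-rigidity \cite{Sc24}. For groups, \cite{Ga26} uses tensor products with the Bernoulli shift on $\cZ$. This device is not available here: two actions of $\cC$ have no tensor product in general, and $\cC$ need not act on $\cZ$ at all \cite{EG23}. Our proof has three main ingredients.

The first says that the Rokhlin property always holds modulo the trace-kernel ideal. We write $B_X$ for the bimodule of $X\in\cC$, and $\bE$ for the natural average over $\cC$ on $B^\infty\cap B'$.

\begin{itheorem}\label{thmD}
For every strongly outer action of $\cC$ on a unital, simple, separable, nuclear, $\cZ$-stable C$^*$-algebra $B$ with traces, there is a projection $p\in B^\infty\cap B'$ such that $\bE(p)=(\dim\cC)^{-1}$ and $pB_Xp=0$ for all non-trivial simple objects $X$.
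\end{itheorem}

Earlier Rokhlin theorems of this type concern groups; see \cite{MS14,GHV22,Ga26}. With $p$ at hand, the averaging method of \cite{Iz04,GPS26} classifies equivariant maps into $B^\infty$.

The second ingredient is an absorption lemma in the spirit of \cite{EK01,MS12}. It compresses the auxiliary summand in the stable uniqueness theorem into the trace-kernel ideal. As a result we need neither equivariant $\cZ$-stability nor a $K_1$-injectivity theorem as in \cite{CGSTW,Sz26}.

The third ingredient is a construction of lifts from $\KC$-classes. We induce a non-equivariant homotopy to an equivariant one, and lift it by evaluating at an operator-valued time, an idea close to Shulman's homotopy lifting theorem \cite{Sh25}. The resulting lift is invariant under reindexing up to unitary equivalence. For this reason algebraic $K_1$ never has to be tracked.

The paper is organised as follows. Section \ref{sec:prelim} contains preliminaries. In Section \ref{sec:rokhlin} we prove Theorem \ref{thmD}, and in Section \ref{sec:lifts} we classify lifts. Section \ref{sec:exist} contains the existence theorem for morphisms. In Section \ref{sec:class} we prove Theorem \ref{thmA} and its corollaries. Section \ref{sec:K} treats classification by K-theory modules.

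\section{Preliminaries}\label{sec:prelim}

\begin{notation}
Throughout, $\cC$ is a strict unitary fusion category with countably many objects. We write $XY$ for $X\otimes Y$. We let $\Irr\ni1$ be a set of representatives of the simple objects, and $d_X$ the dimension of $X$. We put
\[
D=\dim\cC=\sum_{X\in\Irr}d_X^2,\qquad \Omega=\bigoplus_{X\in\Irr}X.
\]
We assume $D>1$, since otherwise Theorem \ref{thmA} is the classification theorem for C$^*$-algebras. We fix standard solutions $R_X\colon1\to\bar XX$ and $\bar R_X\colon1\to X\bar X$ of the conjugate equations. We denote by $\bK$ the compact operators on $\ell^2(\{0,1,2,\dots\})$ and by $\cQ$ the universal UHF algebra.
\end{notation}

\subsection{Actions and morphisms}

A \emph{$\cC$-algebra} is a C$^*$-algebra $A$ with a C$^*$-tensor functor $\alpha$ from $\cC$ to the non-degenerate $A$-$A$-correspondences; see \cite{AKK24,GKN24}. We put
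\[
A(X,Y)=\mathcal K(\alpha(X),\alpha(Y)),\qquad A_X=A(1,X)=\alpha(X).
\]
These spaces form a C$^*$-category without units. It carries the operations $T\mapsto T\otimes1_Z$, and the morphisms of $\cC$ act on it as multipliers. For $a\in A$ and $T\in A(X,Y)$ we abbreviate
\[
aT=(a\otimes1_Y)T,\qquad Ta=T(a\otimes1_X).
\]
Subalgebras, ideals, quotients, corners, multiplier algebras, biduals and sequence algebras of $\cC$-algebras are formed in all the spaces $A(X,Y)$ at once. The same goes for tensor products with C$^*$-algebras that carry no action.

If $A$ is unital, then $A_X$ has a finite \emph{frame} $(\xi_i)$, meaning that $\sum_i\xi_i\xi_i^*=1_X$. For $\xi\in A_X$ we put $\bar\xi=(\xi^*\otimes1_{\bar X})\bar R_X\in A_{\bar X}$. Taking $X$ as the conjugate of $\bar X$, we have $\bar{\bar\xi}=\xi$. The \emph{partial trace} is
\[
\tr_X\colon A(YX,Y'X)\to A(Y,Y'),\qquad \tr_X(T)=(1\otimes\bar R_X^*)(T\otimes1_{\bar X})(1\otimes\bar R_X).
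\]
It is bimodular, and on $A(X,X)$ it is positive and faithful, with $\tr_X(a\otimes1_X)=d_Xa$.

A \emph{morphism} $\varphi\colon A\to B$ of $\cC$-algebras is a family of linear maps $A_X\to B_X$, natural in $X$, such that
\[
\varphi(\xi)^*\varphi(\xi')=\varphi(\xi^*\xi'),\qquad\varphi((\xi\otimes1_Y)\eta)=(\varphi(\xi)\otimes1_Y)\varphi(\eta)
\]
for $\xi,\xi'\in A_X$ and $\eta\in A_Y$. These are the cocycle morphisms of \cite{GN23,GKN24}. For $\Hilb(G,\omega)$ they are the $G$-coherent morphisms of \cite{GPS26}. The invertible ones are the \emph{cocycle conjugacies}. We reserve the word $*$-homomorphism for maps that need not be equivariant.

The formula $\varphi(\xi\eta^*)=\varphi(\xi)\varphi(\eta)^*$ identifies morphisms with the $*$-functors that commute with each $\otimes1_Z$ and with multiplication by morphisms of $\cC$. We only pass from families to functors when $A$ is unital. The one point to check is that $\sum_i\varphi(\xi_i)\varphi(\xi_i)^*=\varphi(1)\otimes1_X$ for a frame. This follows by applying $\varphi$ to $\bar R_X=\sum_i(\xi_i\otimes1_{\bar X})\bar\xi_i$ and using the conjugate equations.

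We write $\varphi\sim\psi$ if $\psi=u\varphi(\cdot)u^*$ for a unitary $u$. We write $\varphi\approx\psi$ if this holds approximately, in the point-norm topology on every $A_X$. We use the following intertwining theorem.

\begin{theorem}[{\cite[Theorem D]{GN23}}]\label{thm:intertwining}
Let $\varphi\colon A\to B$ and $\psi\colon B\to A$ be unital morphisms of separable unital $\cC$-algebras with $\psi\varphi\approx\id_A$ and $\varphi\psi\approx\id_B$. Then $\varphi\approx\Phi$ for some cocycle conjugacy $\Phi$.
\end{theorem}

\subsection{Averaging}

Let $A$ be unital and let $\varphi,\psi\colon A\to E$ be morphisms. An element $t\in E$ is an \emph{intertwiner} if $t\varphi(a)=\psi(a)t$ for all $a\in A$. It is a \emph{$\cC$-intertwiner} if $t\varphi(\xi)=\psi(\xi)t$ for all $X$ and $\xi\in A_X$. By Frobenius reciprocity the latter identity then holds on all $A(X,Y)$. When $\varphi=\psi$, we say that $t$ \emph{$\cC$-commutes} with $\varphi(A)$. The notation $E\cap S'$ always means the ordinary relative commutant.

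For an intertwiner $t=t\varphi(1)$ and a frame $(\xi_i)$ of $A_X$, put
\[
t_X=\sum_i\psi(\xi_i)\,t\,\varphi(\xi_i)^*\in E(X,X),\qquad\bE(t)=\frac1D\sum_{X\in\Irr}d_X\tr_X(t_X).
\]
We have $t_X\varphi(\xi)=\psi(\xi)t$ for $\xi\in A_X$. Hence $t_X$ does not depend on the frame, and $\psi(T)t_X=t_Y\varphi(T)$ for $T\in A(X,Y)$. The map $\bE$ commutes with adjoints, fixes $\cC$-intertwiners, and is bimodular over them. If $\varphi=\psi$ and $t\geq0$, then $D\bE(t)\geq t$.

\begin{lemma}\label{lem:average}
Let $t=t\varphi(1)$ be an intertwiner from $\varphi$ to $\psi$.
\begin{enumerate}
\item $\bE(t)$ is a $\cC$-intertwiner.
\item If $t^*\psi(A_X)t=0$ for all $X\in\Irr\setminus\{1\}$, then $\bE(t)^*\bE(t)=D^{-1}\bE(t^*t)$.
\item Suppose that $\varphi$ and $\psi$ take values in a unital $\cC$-subalgebra $S\subset E$. Let $p\in E\cap S'$ be a projection with $D\bE(p)=1$, the average being taken for the inclusion of $S$. Then $pS_Xp=0$ for $X\in\Irr\setminus\{1\}$. If $t^*t=p\varphi(1)$ and $tt^*=p\psi(1)$, then $w=D\bE(t)$ satisfies $w^*w=\varphi(1)$ and $ww^*=\psi(1)$.
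\end{enumerate}
\end{lemma}

\begin{proof}
(i) This is the usual handle slide. For $\xi\in A_Y$ we have $\psi(\xi)\tr_X(t_X)=\tr_X(t_{YX})\varphi(\xi)$. Write $t_{YX}=\sum_{Z,v}vt_Zv^*$, where $Z\in\Irr$ and $v$ runs over a maximal orthogonal family of isometries $Z\to YX$. Let $u_v\colon\bar ZY\to\bar X$ be the Frobenius transform of $v^*$. Then
\[
\tr_X(vt_Zv^*)=(\bar R_Z^*\otimes1_Y)(t_Z\otimes u_v^*u_v)(\bar R_Z\otimes1_Y).
\]
Frobenius reciprocity is unitary for the inner products given by the categorical trace. So, for fixed $Z$, the morphisms $(d_X/d_Z)u_v^*u_v$ are projections whose sum over $X$ and $v$ is $1_{\bar ZY}$. Therefore $\sum_Xd_X\tr_X(t_{YX})=\sum_Zd_Z\tr_Z(t_Z)\otimes1_Y$, which proves (i).

(ii) The hypothesis gives $t^*t_X=0$ for $X\neq1$, so $t^*\bE(t)=D^{-1}t^*t$. Apply $\bE$ and use (i).

(iii) The equation $p=pD\bE(p)p=p+\sum_{X\neq1}d_X\tr_X(pp_Xp)$ forces $pp_X=0$ for $X\neq1$. Hence $p\xi p=pp_X\xi=0$ for $\xi\in S_X$. For a frame of $A_X$ we have $\sum_i\varphi(\xi_i)p\varphi(\xi_i)^*=p_X\varphi(1)$. So the average of $p\varphi(1)$ with respect to $\varphi$ is $D^{-1}\varphi(1)$, and likewise for $\psi$. Since $t=ptp$, part (ii) applies to $t$ and to $t^*$.
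\end{proof}

\subsection{Equivariant KK-theory}

The functor $\KC$ on separable $\cC$-algebras is homotopy invariant, split exact, and invariant under passing to full corners. It has a Kasparov product, written $x\otimes y$, and a forgetful functor to $\KK$ \cite{AKK24}. For non-separable $E$, we let $\KC(A,E)$ be the inductive limit over the separable $\cC$-subalgebras of $E$.

A \emph{Cuntz pair over $B$} is a pair of morphisms $A\to\cM(B\otimes\bK)$ that agree modulo $B\otimes\bK$.

\begin{theorem}[\cite{GKN24}]\label{thm:stable}
Let $A$ and $B$ be separable $\cC$-algebras. Then $\KC(A,B)$ is the group of homotopy classes of Cuntz pairs over $B$. If $[\varphi,\psi]=0$, then there are a morphism $\sigma\colon A\to\cM(B\otimes\bK)$ and unitaries $u_n\in1+M_2(B\otimes\bK)$ such that $u_n(\varphi\oplus\sigma)(\xi)u_n^*\to(\psi\oplus\sigma)(\xi)$ for all $X$ and $\xi\in A_X$.
\end{theorem}

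Two morphisms $\varphi,\psi\colon A\to S$ that agree modulo an ideal $I$ define a class $[\varphi,\psi]\in\KC(A,I)$. By split exactness, this class is natural in $A$ and in the pair $(S,I)$, and $[\varphi,\psi]+[\psi,\chi]=[\varphi,\chi]$.

\subsection{Traces and sequence algebras}

A \emph{trace} is a bounded positive tracial functional, and $T(A)$ is the set of tracial states. A trace $\tau$ on a unital $\cC$-algebra $A$ induces traces $\tau_X$ on $A(X,X)$ and $X\cdot\tau$ on $A$ by
\[
\tau_X(\eta\xi^*)=\tau(\xi^*\eta),\qquad(X\cdot\tau)(a)=\tau_X(a\otimes1_X).
\]
We have $\tau_{YX}(T\otimes1_X)=(X\cdot\tau)_Y(T)$, and so $Y\cdot(X\cdot\tau)=(YX)\cdot\tau$. An affine map $T(B)\to T(A)$ is \emph{equivariant} if its homogeneous extension commutes with these operations.

Let $B$ be a unital, simple, separable, nuclear, $\cZ$-stable $\cC$-algebra with $T(B)\neq\emptyset$. It has strict comparison and stable rank one \cite{Ro04}. Let $B_\infty=\ell^\infty(B)/c_0(B)$, and let $J=J_B$ be the ideal of those $(b_n)$ with $\sup_{\tau\in T(B)}\tau(b_n^*b_n)\to0$. The traces $X\cdot\tau$, $\tau\in T(B)$, are uniformly bounded for each $X$. Hence
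\[
0\longrightarrow J\longrightarrow B_\infty\overset{q}{\longrightarrow}B^\infty\longrightarrow0
\]
is an extension of $\cC$-algebras. We write $\iota\colon B\to B_\infty$ for the inclusion, and often regard $B$ as a subalgebra of $B_\infty$ or of $B^\infty$. A \emph{limit trace} has the form $(b_n)\mapsto\lim_\omega\tau_n(b_n)$, for a free ultrafilter $\omega$ and a bounded sequence of traces $\tau_n$.

We use Kirchberg's $\varepsilon$-test \cite[Lemma 1.1]{CETW} to pass from approximate to exact solutions of countably many conditions. We also use the following non-equivariant results, in which $S$ is a separable C$^*$-subalgebra.

\begin{enumerate}[label=\textup{(T\arabic*)}]
\item\label{T1} Let $N$ be separable, unital and nuclear. Two $*$-homomorphisms $N\to B^\infty$ that agree on limit traces are unitarily equivalent. Every continuous affine map from $T(B^\infty)$ to the traces of norm at most one on $N$ is induced by a $*$-homomorphism. (Apply \cite[Theorem A and Proposition 2.5]{CETW} to $N\oplus\bC$.)
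\item\label{T2} For $S\subset B^\infty$, every unitary in $B^\infty\cap S'$ has the form $e^{ih}$ with $h=h^*\in B^\infty\cap S'$ \cite[Proposition 2.1]{CETW}.
\item\label{T3} (Uniform property $\Gamma$ \cite{CETWW}.) For $S\subset B^\infty$ and $n\geq1$, there is a projection $r\in B^\infty\cap S'$ with $\tau(ry)=\tau(y)/n$ for all $y\in S$ and all limit traces $\tau$.
\item\label{T4} (Complemented partitions of unity \cite[Theorem I]{CETWW}.) Let $w_1,\dots,w_n\in B_+$ satisfy $\min_i\tau(w_i)<\varepsilon$ for all $\tau\in T(B)$. Then there are projections $e_i\in B^\infty\cap B'$ with sum $1$ such that $\tau(e_iw_i)\leq\varepsilon\tau(e_i)$ for all limit traces $\tau$.
\item\label{T5} For $S\subset B_\infty$, some positive contraction in $J\cap S'$ acts as a unit on $S\cap J$ \cite[Proposition 4.6]{KR14}.
\end{enumerate}

We call a $\cC$-subalgebra $S$ of $B_\infty$ or $B^\infty$ \emph{small} if it is separable and contains $B$. Frames for $B$ are then frames for $S$, so the averages for the inclusions of $B$ and of $S$ agree on $S'$.

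A \emph{cut-off} for a small $S\subset B_\infty$ is a positive contraction $c\in J$ that $\cC$-commutes with $S$ and acts as a unit on $S\cap J$. By faithfulness of the partial traces, $c$ then acts as a unit on every $(S\cap J)(X,Y)$. Cut-offs exist. Indeed, if $c_0$ is given by \ref{T5}, then $(1-c_0)\xi^*x=0$ for $\xi\in B_X$ and $x\in S\cap J$, so $\bE(c_0)$ is a cut-off.

A map $r\colon\bN\to\bN$ with $r(n)\to\infty$ induces a \emph{reindexing} $r^*\colon(b_n)\mapsto(b_{r(n)})$ of $B_\infty$ and of $B^\infty$. The next lemma is Gabe's argument \cite{Gab20}; see also \cite{GN23}.

\begin{lemma}\label{lem:reindex}
Let $A$ be separable and let $\varphi\colon A\to B_\infty$ be a morphism with $r^*\varphi\sim\varphi$ for all reindexings. Then $\varphi\sim\iota\psi$ for a morphism $\psi\colon A\to B$.
\end{lemma}

\begin{proof}
Represent $\varphi$ by set maps $\varphi_n$. Given a finite set and a tolerance, any two $\varphi_n$ and $\varphi_m$ with $n,m$ large are unitarily conjugate on that set up to that tolerance. Otherwise two reindexings of $\varphi$ would be inequivalent. We can therefore choose an increasing $r$ and unitaries $u_k\in B$ such that $\Ad(u_k)\varphi_{r(k)}$ converges on a countable dense subset of each $A_X$. Then $\Ad((u_k))r^*\varphi$ takes values in $\iota(B)$.
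\end{proof}

\section{Strong outerness and Rokhlin projections}\label{sec:rokhlin}

For a trace $\tau$ on $B$, let $L^2(B_X,\tau)$ be the completion of $B_X$ in the norm $\|\xi\|_{2,\tau}=\tau(\xi^*\xi)^{1/2}$.

\begin{definition}
An action of $\cC$ on $B$ is \emph{strongly outer} if $L^2(B_X,\tau)$ has no non-zero $B$-central vector, for all $\tau\in T(B)$ and $X\in\Irr\setminus\{1\}$. We let $\fS$ be the class of unital, simple, separable, nuclear, $\cZ$-stable $\cC$-algebras that have a tracial state and whose action is strongly outer.
\end{definition}

The class $\fS$ is closed under matrix amplification. In this section we fix $B\in\fS$. For a trace $\tau$ and simple $X$ we put $\tau^X=d_X^{-1}X\cdot\tau$. Strong outerness enters the proof of Theorem \ref{thmA} only through the following lemma.

\begin{lemma}\label{lem:local}
Let $\tau$ be a trace on $B$.
\begin{enumerate}
\item For simple $X$ and $\xi,\eta\in B_X$,
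\begin{equation}\label{eq:trace}
\tau(\xi^*\eta)=\tau^X(\tr_X(\eta\xi^*)),\qquad(\tau^X)^{\bar X}=\tau.
\end{equation}
Consequently the same formulas hold for limit traces on $B^\infty$.
\item Let $\cF\subset B$ and $\cF'\subset\bigsqcup_{X\in\Irr\setminus\{1\}}B_X$ be finite, and let $\varepsilon>0$. There are finitely many pairwise orthogonal positive contractions $b_k\in B$ such that $\tau(w)<\varepsilon$, where
\[
w=\Big(1-\sum_kb_k^2\Big)+\sum_{a\in\cF}\sum_k|[b_k,a]|^2+\sum_{\xi\in\cF'}\sum_k|b_k^{1/2}\xi b_k^{1/2}|^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\tau\neq0$. The trace $\tilde\tau=\sum_{X\in\Irr}d_X\,X\cdot\tau$ dominates $\tau$ and satisfies $Y\cdot\tilde\tau=d_Y\tilde\tau$. So the operations $\otimes1_Y$ extend normally to the GNS completions for the traces $\tilde\tau_X$. We obtain an action of $\cC$ on $M=\pi_{\tilde\tau}(B)''$. Let $X,Y\in\Irr$. By Frobenius reciprocity, $M(X,Y)\cong M_{Y\bar X}$ as $M$-bimodules. Strong outerness thus shows that the space of $M$-central elements of $M(X,Y)$ is zero if $X\neq Y$, and is $Z(M)\otimes1_X$ if $X=Y$.

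(i) The functionals $\tau_X$ and $\tau^X\circ\tr_X$ on $M(X,X)$ are normal, and invariant under conjugation by the unitaries of $M\otimes1_X$. Hence both factor through the trace-preserving expectation onto the relative commutant of $M\otimes1_X$. This commutant lies in $M\otimes1_X$, where the functionals agree. This proves the first formula. It gives $\tau(\xi^*\xi)=\tau^X(\bar\xi^*\bar\xi)=(\tau^X)^{\bar X}(\xi^*\xi)$. As $B$ is simple, the elements $\xi^*\xi$ span a dense subspace, and the second formula follows.

(ii) By Connes' theorem \cite{Co76}, $M\cong Z(M)\mathbin{\bar\otimes}\cR$. Choose a unital matrix algebra $K\subset\cR$ such that $\cF$ is close to $Z(M)\vee K$ in $\|\cdot\|_{2,\tilde\tau}$, and put $N=K'\cap M$. For every finite partition of unity $(f_k)$ by projections in $N$,
\[
\sum_k\|[f_k,a]\|_{2,\tilde\tau}^2=2\Big\|a-\sum_kf_kaf_k\Big\|_{2,\tilde\tau}^2\leq2\operatorname{dist}(a,Z(M)\vee K)^2.
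\]
Regard $M$ as a subalgebra of $L=M(\Omega,\Omega)$. The algebra $N'\cap L=K\vee(M'\cap L)$ is block diagonal, by the first paragraph. So the off-diagonal elements $\xi\in\cF'$ are orthogonal to $N\vee(N'\cap L)$. For finitely many such elements, Popa's lemma \cite[A.1.1]{Po94} provides a partition $(f_k)$ in $N$ for which all the sums $\sum_k\|f_k\xi f_k\|_{2,\tilde\tau}^2$ are arbitrarily small. Finally, approximate $\sum_kkf_k$ strongly by self-adjoint elements of $B$, and apply bump functions with disjoint supports to obtain the $b_k$.
\end{proof}

We next construct central projections that are independent of their translates, uniformly over all traces.

\begin{lemma}\label{lem:seed}
Let $S\subset B^\infty$ be small and let $\delta=1/n$ for some $n\geq1$. There is a projection $f\in B^\infty\cap S'$ such that
\[
\tau(fy)=\delta\tau(y),\qquad\tau(\xi^*f\xi f)=\delta^2\tau(\xi^*\xi)
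\]
for all limit traces $\tau$, all $y\in S$, and all $\xi\in S_X$ with $X\in\Irr\setminus\{1\}$.
\end{lemma}

\begin{proof}
It suffices to treat $S=B$, since we can then pass to a fast subsequence of a representative of $f$. Fix $\cF$, $\cF'$ and $\varepsilon$ as in Lemma \ref{lem:local}. By compactness of $T(B)$, there are finitely many families $(b_{ik})_k$ as in that lemma whose elements $w_i$ satisfy $\min_i\tau(w_i)<\varepsilon$ on $T(B)$. Take $e_i$ from \ref{T4}. Enumerate the pairwise orthogonal positive contractions $e_ib_{ik}$ as $c_1,\dots,c_m$, and put $c=\sum_lc_l$. For normalised limit traces $\tau$, and for $a\in\cF$ and $\xi\in\cF'$, each of
\begin{equation}\label{eq:errors}
\tau\Big(1-\sum_lc_l^2\Big),\qquad\sum_l\|[c_l,a]\|_{2,\tau}^2,\qquad\sum_l\tau(\xi^*c_l\xi c_l)
\end{equation}
is at most $\sum_i\tau(e_iw_i)\leq\varepsilon$. In particular $\tau(1-c)\leq\varepsilon$.

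Choose projections $r_1,\dots,r_m$ successively. Here $r_l$ is given by \ref{T3} for the small algebra $S_l$ generated by $c_1,\dots,c_m$ and $r_1,\dots,r_{l-1}$. By \eqref{eq:trace},
\begin{equation}\label{eq:fresh}
\tau(\xi^*r_l\eta)=\delta\tau(\xi^*\eta)=\tau(\xi^*\eta r_l),\qquad\xi,\eta\in(S_l)_X,\ X\in\Irr.
\end{equation}
Put $f=\sum_lc_lr_l$. This is a positive contraction with $\tau(f-f^2)\leq\varepsilon$ and $\tau(fy)=\delta\tau(cy)$ for $y\in B$. Moreover,
\[
\|[f,a]\|_{2,\tau}^2=\delta^2\|[c,a]\|_{2,\tau}^2+(\delta-\delta^2)\sum_l\|[c_l,a]\|_{2,\tau}^2.
\]
For $l\neq l'$, apply \eqref{eq:fresh} first to the larger index and then to the smaller one. This gives
\[
\tau(\xi^*c_lr_l\xi c_{l'}r_{l'})=\delta^2\tau(\xi^*c_l\xi c_{l'}).
\]
For $l=l'$, both sides lie between $0$ and $\tau(\xi^*c_l\xi c_l)$. Hence $|\tau(\xi^*f\xi f)-\delta^2\tau(\xi^*c\xi c)|\leq\varepsilon$ by \eqref{eq:errors}. By \eqref{eq:trace}, $|\tau(\xi^*c\xi c)-\tau(\xi^*\xi)|\leq C\varepsilon$, where $C$ depends only on $\xi$.

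So $f$ satisfies all the required conditions on $\cF$ and $\cF'$ up to errors that tend to zero with $\varepsilon$, uniformly in $\tau$. The $\varepsilon$-test finishes the proof.
\end{proof}

\begin{definition}
A \emph{Rokhlin projection} for a small $S\subset B^\infty$ is a projection $p\in B^\infty\cap S'$ such that $D\bE(p)=1$ and $\tau(py)=\tau(y)/D$ for all $y\in S$ and all limit traces $\tau$.
\end{definition}

By Lemma \ref{lem:average}(iii), the next result contains Theorem \ref{thmD}. In the spirit of Popa's incremental patching, we build $p$ from many small pieces. Each piece is placed where the translates of the earlier ones leave room.

\begin{theorem}\label{thm:rokhlin}
Every small $S\subset B^\infty$ has a Rokhlin projection.
\end{theorem}

\begin{proof}
Let $\delta=1/n$ be small and put $\lambda=1-2D\delta^{1/2}$.

\emph{Step 1: one piece.} Let $S$ be small. For self-adjoint $a,b\in B^\infty\cap S'$, write $a\preceq b$ if $\tau(ya)\leq\tau(yb)$ for all $y\in S_+$ and all limit traces $\tau$. Each functional $\tau(y\,\cdot)$ is a trace on $B^\infty\cap S'$. For $t\in B^\infty\cap S'$, $y\in B^\infty$, and a frame $(\xi_i)$ of $B_X$ with $X$ simple, \eqref{eq:trace} gives
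\begin{equation}\label{eq:dual}
\tau(y\,\tr_X(t_X))=\sum_i\tau^{\bar X}(\xi_i^*y\xi_it).
\end{equation}
It follows that $\bE$ preserves $\preceq$.

Take $f$ from Lemma \ref{lem:seed}, and put $z=D\bE(f)$ and $z'=z-f$. Then $0\leq z'\leq D$. Apply \eqref{eq:dual} with $t=f$ and with $y^{1/2}fy^{1/2}$ in place of $y$. Using Lemma \ref{lem:seed} for the vectors $y^{1/2}\xi_i$, and then \eqref{eq:dual} with $t=1$, we get
\[
\tau(yfz'f)=\delta^2\sum_{X\neq1}d_X^2\,\tau(y),\qquad y\in S_+.
\]
Since $(z-1)f=z'f$, it follows that $f(z-1)^2f=fz'^2f\preceq D^2\delta^2$.

Put $h=\max(1,z)^{-1/2}$ and define
\[
x=hfh,\qquad g=D\bE(x)=\min(1,z).
\]
Then $0\leq x\leq g\leq1$ and $x\preceq\delta$. As $0\leq1-h^2\leq|z-1|$, the Cauchy--Schwarz inequality gives $f(1-h^2)f\preceq D\delta^{3/2}$. Also $(fh^2f)^2\geq2fh^2f-f$. Therefore
\begin{equation}\label{eq:x}
\lambda\delta\preceq x^2\leq x\preceq\delta.
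\end{equation}
Applying $D\bE$ gives $\lambda D\delta\preceq g\preceq D\delta$. Since $g\geq x$, we have $g^{1/2}xg^{1/2}\succeq x^2$, and so $g^2=D\bE(g^{1/2}xg^{1/2})\succeq\lambda D\delta$. Thus
\begin{equation}\label{eq:g}
1-g\preceq1-\lambda D\delta,\qquad(1-g)^2\succeq1-(2-\lambda)D\delta.
\end{equation}

\emph{Step 2: patching.} Put $S_0=B$. Given $S_k$, construct $x_k$ and $g_k$ for $S_k$ as in Step 1, and let $S_{k+1}$ be the small algebra generated by $S_k$ and $x_k$. It contains $g_k$. The $g_k$ commute with each other and $\cC$-commute with $B$. Put
\[
v_k=\prod_{j<k}(1-g_j)\in S_k,\qquad p=\sum_{k<m}x_kv_k\in B^\infty\cap B'.
\]
Each summand of $p$ is positive, and $0\leq p\leq D\bE(p)=\sum_{k<m}g_kv_k=1-v_m$. For $y\in B_+$, induction using \eqref{eq:x} and \eqref{eq:g} gives $\tau(v_m)\leq(1-\lambda D\delta)^m\tau(1)$ and
\begin{align*}
\tau(yp)&\leq\delta\sum_{k<m}(1-\lambda D\delta)^k\,\tau(y)\leq\frac{\tau(y)}{\lambda D},\\
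\tau(yp^2)&\geq\sum_{k<m}\tau(yx_k^2v_k^2)\geq\lambda\delta\sum_{k<m}(1-(2-\lambda)D\delta)^k\,\tau(y).
\end{align*}
The last expression tends to $\lambda\tau(y)/((2-\lambda)D)$ as $m\to\infty$. Take $\delta$ small and then $m$ large. Then $\tau(p-p^2)$, $\tau(1-D\bE(p))$ and $|\tau(yp)-\tau(y)/D|$ are arbitrarily small, uniformly over normalised limit traces and positive contractions $y\in B$. The $\varepsilon$-test gives a Rokhlin projection for $B$. A fast subsequence of it is a Rokhlin projection for any given small $S$.
\end{proof}

\begin{proposition}\label{prop:tracial}
Let $N$ be a separable, unital, nuclear $\cC$-algebra.
\begin{enumerate}
\item If two morphisms $\varphi,\psi\colon N\to B^\infty$ agree on limit traces, then $\varphi\sim\psi$.
\item Let $\varphi\colon N\to B_\infty$ be a unital morphism. Every unitary in $B^\infty$ that $\cC$-commutes with $q\varphi(N)$ lifts to a unitary in $B_\infty$ that $\cC$-commutes with $\varphi(N)$.
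\end{enumerate}
\end{proposition}

\begin{proof}
(i) By \ref{T1} there is a unitary intertwiner $u$. Let $p$ be a Rokhlin projection for a small algebra containing $u$, $\varphi(N)$ and $\psi(N)$. By Lemma \ref{lem:average}, the element $D\bE(pu\varphi(1))+u(1-\varphi(1))$ is a unitary $\cC$-intertwiner.

(ii) By \ref{T2}, the given unitary is $u=e^{ih}$ with $h\in B^\infty\cap q\varphi(N)'$. Let $p$ be a Rokhlin projection for a small algebra containing $h$ and $q\varphi(N)$. For $x\in C^*(1,h)$ put $\mu(x)=D\bE(px)$, averaging with respect to $q\varphi$. By Lemma \ref{lem:average}, $\mu$ is unital and $\mu(x)^*\mu(x)=\mu(x^*x)$. So $\mu$ is a $*$-homomorphism, and $e^{i\mu(h)}=\mu(u)=u$.

Lift $\mu(h)$ to a self-adjoint $k\in B_\infty$. Let $c$ be a cut-off for a small algebra containing $k$ and $\varphi(N)$. Then $(1-c)k$ is a self-adjoint lift of $\mu(h)$ that $\cC$-commutes with $\varphi(N)$. Its exponential is the required unitary.
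\end{proof}

\section{Equivariant lifts along the trace-kernel extension}\label{sec:lifts}

In this section $B\in\fS$, and $A$ is a unital, simple, separable, nuclear $\cC$-algebra. We fix a morphism $\theta\colon A\to B^\infty$ such that
\begin{equation}\label{eq:half}
\tau(\theta(1))=\tfrac12\tau(1)\quad\text{for all limit traces }\tau.
\end{equation}
In applications we start from a unital morphism, and arrange \eqref{eq:half} by passing to $M_2(B)$ and $\theta\oplus0$. A \emph{lift} is a morphism $\varphi\colon A\to B_\infty$ with $q\varphi=\theta$.

We begin with a non-equivariant lemma. It is a form of Matui and Sato's property (SI) \cite{MS12}; compare also \cite{EK01}.

\begin{lemma}\label{lem:SI}
Let $L\subset B_\infty$ be a separable unital C$^*$-subalgebra with $q(L)$ nuclear. Suppose that each non-zero positive element of $q(L)$ is bounded away from zero on the normalised limit traces. For every completely positive map $\rho\colon q(L)\to M_n(J)$ there is $t\in M_{1,n}(J)$ with $t^*xt=\rho(q(x))$ for all $x\in L$.
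\end{lemma}

\begin{proof}
Call $\rho$ \emph{good} if, for every separable $J_0\subset J$, such a $t$ exists with $J_0t=0$. Point-norm limits of good maps are good, by the $\varepsilon$-test. Sums of good maps are good: having chosen $t$ for the first summand, choose $t'$ for the second so that also $t^*Lt'=0$, and take $t+t'$.

Let $\omega$ be a pure state of $q(L)$ and let $e\in J$ be a positive contraction. We claim that $\omega(\cdot)e$ is good. Fix $J_0$, a finite set $\cF\subset L$, and $\varepsilon>0$. By excision \cite{AAP86}, there is a positive contraction $a\in L$ with $\omega q(a)=1$ and $\|a(x-\omega q(x))a\|<\varepsilon$ for $x\in\cF$. By \ref{T5}, choose a positive contraction $c\in J\cap L'$ that acts as a unit on $J_0$. Put $b=(1-c)(a-\frac12)_+$.

The element $q(b)\in q(L)$ is non-zero. So for some $\beta>0$ we have $\tau(b)\geq3\beta$ for all normalised limit traces. Represent $b$ and $e$ by positive contractions $b_k$ and $e_k$. For large $k$ and all $\tau\in T(B)$,
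\[
d_\tau((e_k-\varepsilon/2)_+)\leq2\tau(e_k)/\varepsilon<\beta\leq d_\tau((b_k-\beta)_+).
\]
Strict comparison gives $t_k\in\overline{(b_k-\beta)_+B}$ with $t_k^*t_k=(e_k-\varepsilon)_+$. Then $t=(t_k)$ lies in $J\cap bB_\infty$. Hence $J_0t=0$, and $t=at'$ for some $t'$ with $\|t'\|\leq2$. Thus $\|t^*xt-\omega q(x)(e-\varepsilon)_+\|\leq4\varepsilon$ for $x\in\cF$. The claim follows from the $\varepsilon$-test.

Next consider a map
\begin{equation}\label{eq:elementary}
q(x)\mapsto\sum_{i,j}\omega q(a_i^*xa_j)\,y_i^*y_j,\qquad a_i\in L,\ y_i\in M_{1,n}(J).
\end{equation}
Choose $e$ with $ey_j=y_j$ for all $j$, and choose $t_0$ for $\omega(\cdot)e$ with $J_0a_jt_0=0$ for all $j$. Then $t=\sum_ja_jt_0y_j$ shows that \eqref{eq:elementary} is good.

By nuclearity, $\rho$ is a point-norm limit of maps that factor through matrix algebras $M_k$. Apply the Krein--Milman theorem on $M_k(q(L))$ to the first factor, and take a square root of the Choi matrix of the second. This shows that $\rho$ is a point-norm limit of finite sums of maps of the form \eqref{eq:elementary}. So $\rho$ is good.
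\end{proof}

We identify $B_\infty$ with the corner of $B_\infty\otimes\bK$ given by $e=1\otimes e_{00}$, and put $\cW=(B_\infty\otimes\bK)^{**}$. Let $S\subset B_\infty$ be small with $\theta(A)\subset q(S)$, and put $I=S\cap J$. Both $\cM(S\otimes\bK)$ and $\cM(I\otimes\bK)$ are subalgebras of $\cW$. Let $S_\theta=S\cap q^{-1}(\theta(A))$. As $\theta$ is injective, there is a surjection $\pi\colon S_\theta\to A$ with $\theta\pi=q$, and its kernel is $I$.

\begin{lemma}\label{lem:absorb}
Let $\sigma\colon A\to\cW$ be a morphism with $\sigma(1)e=0$ whose range multiplies $I\otimes\bK$ into itself. Put $\tilde x=x+\sigma\pi(x)$ for $x\in S_\theta(X,Y)$, and let $\cT=\{\tilde x:x\in S_\theta\}+I\otimes\bK$. There is a point-norm continuous path of morphisms $\Gamma_s\colon\cT\to\cW$, $s\in[0,1]$, such that:
\begin{enumerate}
\item every $\Gamma_s$ fixes the elements $\tilde x$ and maps $I\otimes\bK$ into $J\otimes\bK$;
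\item $\Gamma_0$ is the inclusion, and $\Gamma_1(I\otimes\bK)\subset J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P\in\cW$ be the support projection of $I\otimes\bK$, and put $P'=P(1-e)$. The projection $P$ $\cC$-commutes with $S$ and with $\sigma(A)$. We define morphisms $\sigma_0,\psi\colon A\to\cW$ by $\sigma_0=\sigma(\cdot)P'$ and $\psi\pi(x)=x(1-P)$.

Let $p$ be a Rokhlin projection for $q(S)$, and lift it to a positive contraction $f_0$. Let $c$ be a cut-off for a small algebra containing $S$ and $f_0$. Then $f=(1-c)f_0$ lifts $p$, and $fS_Xf=0$ for $X\in\Irr\setminus\{1\}$.

Let $L$ be the C$^*$-algebra generated by $1$, $f$ and the underlying algebra of $S_\theta$. Then $q(L)\cong(A\oplus\bC)\otimes\bC^2$. The units of its four simple summands have constant non-zero trace, by \eqref{eq:half} and the choice of $p$. So Lemma \ref{lem:SI} applies to $L$. Define a $*$-homomorphism $\rho\colon q(L)\to\cM(I\otimes\bK)$ by
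\[
\rho(1)=\rho(p)=P',\qquad\rho(\theta(a))=\sigma_0(a).
\]
Let $h\in I$ be strictly positive. By Lemma \ref{lem:SI} and the $\varepsilon$-test, there are $t_1,t_2,\ldots\in J$ such that
\[
t_i^*xt_j=h\,\rho(q(x))_{ij}\,h,\qquad x\in L,\ i,j\geq1.
\]
Take polar decompositions $t_i=v_ih$ in the bidual, and put $t=\sum_iv_i\otimes e_{0i}\in\cW$. Then
\[
t=et,\qquad t(I\otimes\bK)\subset J\otimes\bK,\qquad t^*xt=\rho(q(x))\quad(x\in L).
\]
Since $\rho$ is multiplicative, $xt=t\rho(q(x))$ for $x\in L$. In particular $Pt=0$ and $ft=t$, and $t$ is an intertwiner from $\sigma_0$ to $\psi$. Moreover, $t^*\psi(A_X)t\subset t^*fS_Xft=0$ for $X\in\Irr\setminus\{1\}$. By Lemma \ref{lem:average},
\[
v=D^{1/2}\,\bE(t\sigma_0(1))+t(P'-\sigma_0(1))
\]
is a $\cC$-intertwiner from $\sigma_0$ to $\psi$ with $v^*v=P'$ and $v=(1-P)ev$.

We still have $v(I\otimes\bK)\subset J\otimes\bK$. Indeed, for $k\in I\otimes\bK$ the element $\bE(t\sigma_0(1))k$ is a finite linear combination of terms $\tr_X(x\,t\,\sigma(\pi(x))^*k)$ with $x\in(S_\theta)_X$, and $\sigma(\pi(x))^*k$ belongs to $(I\otimes\bK)(X,1)$.

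Now put
\[
w_s=Pe+(1-s)^{1/2}P'+s^{1/2}v.
\]
The three summands have orthogonal ranges, so $w_s^*w_s=P$. Each summand $\cC$-commutes with the elements $\tilde x$; for the last one, $\tilde xv=\psi\pi(x)v=v\sigma_0\pi(x)=v\tilde x$. If $\tilde x\in I\otimes\bK$, then $\tilde x=x\in I$ and $w_sxw_s^*=x$. Hence $\Gamma_s(\tilde x+k)=\tilde x+w_skw_s^*$ is a well-defined morphism, and (i) holds. Finally $w_0=P$ and $w_1=ew_1$, which gives (ii).
\end{proof}

\begin{definition}
A \emph{stable lift} of $\theta$ is a Cuntz pair $(\Phi,\sigma)$ over a small $S\subset B_\infty$ such that $\sigma(1)e=0$ and $(q\otimes\id)(\Phi-\sigma)=\theta\otimes e_{00}$. A \emph{homotopy} of stable lifts is a Cuntz pair over some $C([0,1],S)$ all of whose evaluations are stable lifts.
\end{definition}

Inclusions of small algebras are unital, so $S$ can always be enlarged.

\begin{theorem}\label{thm:lifts}
\leavevmode
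\begin{enumerate}
\item If $\varphi$ and $\psi$ are lifts with $[\varphi,\psi]=0$ in $\KC(A,J)$, then $\varphi\sim\psi$.
\item For every lift $\varphi$ and every $y\in\KC(A,J)$, there is a lift $\psi$ with $[\psi,\varphi]=y$.
\item Every stable lift is homotopic to one of the form $(\varphi+\sigma,\sigma)$, where $\varphi$ is a lift. The homotopy class determines $\varphi$ up to unitary equivalence.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Choose $S$ containing $\varphi(A)$ and $\psi(A)$ such that $[\varphi,\psi]=0$ in $\KC(A,I)$. Theorem \ref{thm:stable} gives $\sigma\colon A\to\cM(I\otimes\bK)$ with $\sigma(1)e=0$, and unitaries $1+k_n$ with $k_n\in I\otimes\bK$, such that
\[
\varphi(\xi)-\psi(\xi)+k_n(\varphi+\sigma)(\xi)-(\psi+\sigma)(\xi)k_n\longrightarrow0,\qquad\xi\in A_X.
\]
Apply $\Gamma_1$ from Lemma \ref{lem:absorb}. The unitaries $u_n=1+\Gamma_1(k_n)\in B_\infty$ satisfy $u_n\varphi(\xi)-\psi(\xi)u_n\to0$. The $\varepsilon$-test gives $\varphi\sim\psi$.

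(ii) Choose $S\supset\varphi(A)$ such that $y$ is represented by a Cuntz pair $(\sigma',\sigma)$ over $I$. We may assume $\sigma'(1)e=\sigma(1)e=0$. Apply Lemma \ref{lem:absorb} to $\sigma$. The range of $\Gamma_1$ commutes with $e$, so $\Gamma=e\Gamma_1(\cdot)\colon\cT\to B_\infty$ is a morphism. We have $\Gamma(\varphi+\sigma)=\varphi$, and $\psi=\Gamma(\varphi+\sigma')$ is a lift. By naturality, $[\psi,\varphi]$ is the image of $[\sigma',\sigma]$ under $\Gamma_1\colon I\otimes\bK\to J\otimes\bK$. This map is homotopic to the inclusion, so $[\psi,\varphi]=y$.

(iii) Let $(\Phi,\sigma)$ be a stable lift over $S$, and apply Lemma \ref{lem:absorb} to $\sigma$. We have $\Phi\pi(x)-\tilde x\in I\otimes\bK$, so $\Phi$ takes values in $\cT$. The pairs $(\Gamma_s\Phi,\sigma)$ form a homotopy of stable lifts over a larger small algebra, and $\Gamma_1\Phi=\varphi+\sigma$ for a lift $\varphi$.

Given stable lifts $(\Phi,\sigma)$ and $(\Phi',\sigma')$, use the index set $\{0\}\sqcup\bN\sqcup\bN'$, with two copies of the positive integers. Let the first pair act on $\{0\}\sqcup\bN$ and the second on $\{0\}\sqcup\bN'$. Then $\Phi+\sigma'$ and $\Phi'+\sigma$ are morphisms that agree modulo $J\otimes\bK$. Their class in $\KC(A,J)$ is unchanged by homotopies of either stable lift. For $\Phi=\varphi+\sigma$ and $\Phi'=\varphi'+\sigma'$ it equals $[\varphi,\varphi']$. If these two stable lifts are homotopic, then $[\varphi,\varphi']=[\varphi,\varphi]=0$, and (i) applies.
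\end{proof}

\section{Existence of morphisms}\label{sec:exist}

\subsection{The regular action}

Let $F$ be the $\cC$-algebra with $F(X,Y)=\cC(\Omega X,\Omega Y)$. Its underlying algebra is $\bC^{\Irr}$, with minimal projections $e_Z$. For a group it is $C(G)$ with the translation action. Put $p=e_1$. For simple $X$, the element $p_X$ is the projection $d_X^{-1}R_XR_X^*$ on the summand $\bar XX$ of $\Omega X$. Hence $d_X\tr_X(p_X)=e_{\bar X}$, and so $D\bE(p)=1$.

In a tensor product $N\otimes F$, the action is always on the second factor only. For a unital $\cC$-algebra $A$ and large $n$, we construct morphisms
\[
\eta_A\colon A\to M_n(A)\otimes F,\qquad\epsilon_A\colon A\otimes F\to M_n(A).
\]

Let $H(W)=\cC(1,\Omega W)$. This Hilbert space is one-dimensional for simple $W$. By Frobenius reciprocity and the Yoneda lemma, composition with $f\otimes1_W$ identifies the elements $f\in F(X,Y)$ with the families of linear maps $f_W\colon H(XW)\to H(YW)$ that are natural in $W$. In this picture $(f\otimes1_Z)_W=f_{ZW}$. For $W\in\Irr$, choose Hilbert module isometries $V_W\colon A_W\to A^n\otimes H(W)$, with $V_1$ the inclusion of the first coordinate. Extend them to all $W$ by naturality, and put
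\[
\eta_A(T)_W=V_{YW}(T\otimes1_W)V_{XW}^*,\qquad T\in A(X,Y).
\]
This is a morphism, and $p\,\eta_A(a)=(a\oplus0)\otimes p$ for $a\in A$.

For $\epsilon_A$, choose an isometry $V\colon A_\Omega\to A^n$ and put
\[
\epsilon_A(a\otimes f)=(V\otimes1_Y)\,af\,(V\otimes1_X)^*,\qquad f\in F(X,Y).
\]
For a trace $\tau$ on $A$ and for $a\in A$, the definitions give
\begin{equation}\label{eq:indtrace}
(\Tr\otimes\tau)\big(\epsilon_A(a\otimes e_Z)\big)=(Z\cdot\tau)(a),\qquad(\Tr\otimes\tau)\big(e_Z\,\eta_A(a)\big)=(\bar Z\cdot\tau)(a).
\end{equation}

The next lemma is a version of the adjunction between induction and restriction. Part (ii) is only needed in Section \ref{sec:K}.

\begin{lemma}\label{lem:adjunction}
\leavevmode
\begin{enumerate}
\item Let $A$ be a separable unital $\cC$-algebra and $N$ a separable unital C$^*$-algebra. The map $\KC(A,N\otimes F)\to\KK(A,N)$ that forgets the action and cuts down by $p$ is injective.
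\item For every separable $\cC$-algebra $E$, the map $\KC(F,E)\to K_0(E)$, $x\mapsto x_*[p]$, is bijective.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\varphi_+,\varphi_-)$ and $(\psi_+,\psi_-)$ be Cuntz pairs. Suppose that there are $\cC$-intertwiners $w_\pm$ from $\varphi_\pm$ to $\psi_\pm$ with $w_\pm^*w_\pm=\varphi_\pm(1)$ and $w_\pm w_\pm^*=\psi_\pm(1)$, such that $w_+-w_-$ is compact. Then the pairs have the same class: a homotopy is given by conjugating $\varphi_\pm$ with the column with entries $(1-s)^{1/2}\varphi_\pm(1)$ and $s^{1/2}w_\pm$.

(i) Let $(\varphi_+,\varphi_-)$ be a Cuntz pair over $N\otimes F$, and let $\chi_\pm=p\varphi_\pm\colon A\to\cM(N\otimes\bK)$ be the associated $*$-homomorphisms. Put $\psi_\pm=(\id_{M_n}\otimes\chi_\pm\otimes\id_F)\eta_A$, and place $\varphi_\pm$ in the upper left corner of $M_n$. Then $t_\pm=p\varphi_\pm(1)=p\psi_\pm(1)$ is an intertwiner from $\varphi_\pm$ to $\psi_\pm$. By Lemma \ref{lem:average}(iii), the elements $w_\pm=D\bE(t_\pm)$ are partial isometries as above. The formula for $\bE$ shows that $w_+-w_-$ is compact. So $[\varphi_+,\varphi_-]=[\psi_+,\psi_-]$. A null-homotopy of $(\chi_+,\chi_-)$ induces one of $(\psi_+,\psi_-)$, which proves (i).

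(ii) By Kasparov's stabilisation theorem there is an adjointable isometry $V\colon(E\otimes\bK)_\Omega\to E\otimes\bK$. Let $V_1$ be its restriction to the summand $1$ of $\Omega$. The formula for $\epsilon$ assigns to each projection $g\in\cM(E\otimes\bK)$ a morphism $\epsilon(g\otimes\cdot)\colon F\to\cM(E\otimes\bK)$ that sends $p$ to $V_1gV_1^*$. This assignment respects Cuntz pairs and homotopies, so it defines a right inverse of the map in (ii).

Given a Cuntz pair $(\varphi_+,\varphi_-)$ on $F$, put $\psi_\pm=\epsilon(\varphi_\pm(p)\otimes\cdot)$ and $t_\pm=V_1\varphi_\pm(p)$. We have $pF_Xp=0$ for $X\in\Irr\setminus\{1\}$, and $D\bE(p)=1$. So by Lemma \ref{lem:average}(ii), the elements $w_\pm=D\bE(t_\pm)$ are again as above. Thus the right inverse is surjective.
\end{proof}

\subsection{The existence theorem}

\begin{theorem}\label{thm:existence}
Let $A$ be a unital, simple, separable, nuclear $\cC$-algebra, let $B\in\fS$, and let $\kappa\in\KC(A,B)$ satisfy $\kappa_*[1_A]=[1_B]$. Let $\vartheta\colon A\to B$ be a unital $*$-homomorphism such that $T(\vartheta)$ is equivariant, and such that $\vartheta$ and $\kappa$ have the same image in $\KK(A,B\otimes\cQ)$. Then there is a unital morphism $\varphi\colon A\to B$ with
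\[
T(\varphi)=T(\vartheta),\qquad\iota_*[\varphi]=\iota_*\kappa\ \text{ in }\KC(A,B_\infty).
\]
\end{theorem}

\begin{proof}
\emph{Step 1: an auxiliary algebra.} Let $\widetilde N=M_n(B\otimes\cQ)\otimes F$. Let $i\colon B\to\widetilde N$ be $\eta_B$ followed by the inclusion $B\subset B\otimes\cQ$. Let $\lambda\colon A\to\widetilde N$ be $\eta_A$ followed by $\vartheta$ and the same inclusion. By Lemma \ref{lem:adjunction}(i) we have $[\lambda]=i_*\kappa$. In particular $[\lambda(1)]=[i(1)]$ in $K_0(\widetilde N)$. As $\widetilde N$ has stable rank one, we may conjugate $\lambda$ by a unitary so that $\lambda(1)=i(1)$. The projection $i(1)$ is full. Put $N=i(1)\widetilde Ni(1)$. Then $i$ and $\lambda$ are unital morphisms into $N$, and
\begin{equation}\label{eq:lambda}
[\lambda]=i_*\kappa\quad\text{in }\KC(A,N).
\end{equation}

By \ref{T1}, there is a $*$-homomorphism $j_0\colon B\otimes\cQ\to B^\infty$ with $\tau j_0=D^{-1}\tau|_B\otimes\tau_\cQ$ for all traces $\tau$ on $B^\infty$. Applying $j_0$ and then $\epsilon_{B^\infty}$ gives a morphism $j\colon\widetilde N\to M_m(B^\infty)$. By \eqref{eq:indtrace}, the trace $(\Tr\otimes\tau)j$ depends only on $\tau|_B$. By \eqref{eq:trace} we have $\bar Z\cdot(Z\cdot\tau|_B)=d_Z^2\tau|_B$. Together with the equivariance of $T(\vartheta)$, this gives
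\begin{align*}
(\Tr\otimes\tau)ji&=\frac1D\sum_{Z\in\Irr}\bar Z\cdot(Z\cdot\tau|_B)=\tau|_B,\\
(\Tr\otimes\tau)j\lambda&=\frac1D\sum_{Z\in\Irr}\bar Z\cdot\big((Z\cdot\tau|_B)\circ\vartheta\big)=\tau|_B\circ\vartheta.
\end{align*}
By Proposition \ref{prop:tracial}(i) for $M_m(B)$, we may conjugate $j$ so that $ji=q\iota\oplus0$. Then $j$ restricts to a unital morphism $j\colon N\to B^\infty$ with $ji=q\iota$. Put $\theta=j\lambda$.

\emph{Step 2: lifting the mapping cylinder.} Let
\[
\Cyl=\{(b,g)\in B\oplus C([0,1],N):g(0)=i(b)\}.
\]
Choose a small $S\subset B_\infty$ with $q(S)=j(N)$, and a cut-off $c$ for $S$. The formula $\mu(h\otimes x)=h(1-c)x$ defines a morphism $\mu\colon C([0,1])\otimes S\to B_\infty$. It vanishes on $C_0((0,1],S\cap J)$, and $q\mu=q\,\ev_1$. For $(b,g)\in\Cyl(X,Y)$, lift $jg$ to a continuous path $x$ in $S(X,Y)$ with $x(0)=\iota(b)$, and put $\Lambda_{S,c}(b,g)=\mu(x)$. This does not depend on the choice of $x$. So $\Lambda_{S,c}\colon\Cyl\to B_\infty$ is a unital morphism, and
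\begin{equation}\label{eq:Lambda}
q\Lambda_{S,c}(b,g)=j(g(1)),\qquad\Lambda_{S,c}(b,i(b))=\iota(b).
\end{equation}

Any two of these morphisms are homotopic through morphisms satisfying \eqref{eq:Lambda}. Indeed, for fixed $S$ the cut-offs form a convex set. Given two choices $S$ and $S'$, a cut-off $c''$ for the small algebra that they generate is a cut-off for both, and $\Lambda_{S,c''}=\Lambda_{S',c''}$.

\emph{Step 3: the lift.} Represent $\kappa$ by a Cuntz pair over $B$. By \eqref{eq:lambda}, its image over $N$ is homotopic to $(\lambda\otimes e_{00},0)$. The pair and the homotopy together form a Cuntz pair $z=(z_+,z_-)$ over $\Cyl$. Its image over $B$ represents $\kappa$, and $\ev_1z=(\lambda\otimes e_{00},0)$.

We normalise $z$ as follows. Identify $\bK$ with $M_2\otimes\bK$. Conjugate both $z_\pm$ by a scalar isometry whose range is orthogonal to $1_2\otimes e_{00}$, and then conjugate $z_+$ by a suitable scalar unitary in $1+M_2\otimes\bK$. This does not change the class of $z$, and we obtain
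\[
z_-(1)(1_2\otimes e_{00})=0,\qquad\ev_1z=\big((\lambda\oplus0)\otimes e_{00},\,0\big).
\]

By \eqref{eq:Lambda}, the pair $\Lambda_{S,c}z$ is a stable lift of $\theta\oplus0\colon A\to M_2(B)^\infty$. By Step 2, its homotopy class does not depend on $(S,c)$. Let $\varphi'\colon A\to M_2(B_\infty)$ be the lift that Theorem \ref{thm:lifts}(iii) associates with it. The embedding $b\mapsto(b,i(b))$ is a homotopy inverse of the projection $\Cyl\to B$. So \eqref{eq:Lambda} gives
\[
[\varphi']=[\Lambda_{S,c}z]=\iota_*\kappa\quad\text{in }\KC(A,B_\infty).
\]

\emph{Step 4: descent to $B$.} Let $r^*$ be a reindexing. For a limit trace $\tau$, the traces $\tau$ and $\tau r^*$ agree on $B$. Hence $j$ and $r^*j$ agree on limit traces. By Proposition \ref{prop:tracial}(i), $r^*j=\Ad(\bar u)j$ for a unitary $\bar u\in B^\infty$. Since $r^*ji=ji=q\iota$, the unitary $\bar u$ $\cC$-commutes with $B$. By Proposition \ref{prop:tracial}(ii), it lifts to a unitary $u\in B_\infty$ that $\cC$-commutes with $B$.

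The unital endomorphism $\Theta=\Ad(u^*)r^*$ of $B_\infty$ satisfies $\Theta\iota=\iota$ and maps $J$ into $J$. The induced endomorphism of $B^\infty$ fixes $j(N)$ pointwise. It follows that $\Theta(S)$ is small, that $q(\Theta(S))=j(N)$, and that $\Theta(S)\cap J=\Theta(S\cap J)$. So $\Theta(c)$ is a cut-off for $\Theta(S)$, and
\[
\Theta\Lambda_{S,c}=\Lambda_{\Theta(S),\Theta(c)}.
\]
Moreover, $\Theta$ preserves stable lifts of $\theta\oplus0$ and their homotopies. So the lifts $\Theta\varphi'$ and $\varphi'$ are associated with homotopic stable lifts. By Theorem \ref{thm:lifts}(iii), $r^*\varphi'\sim\Theta\varphi'\sim\varphi'$.

Lemma \ref{lem:reindex} now gives a morphism $\varphi\colon A\to M_2(B)$ with $\iota\varphi\sim\varphi'$. Then $\iota_*[\varphi]=\iota_*\kappa$. As $K_0(\iota)$ is injective, $[\varphi(1)]=[1_B]$. By stable rank one we may conjugate $\varphi$ to a unital morphism into $B$. It induces $T(\vartheta)$, because $\tau\theta=\tau|_B\circ\vartheta$ for all limit traces $\tau$.
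\end{proof}

\section{Classification}\label{sec:class}

Theorem \ref{thm:existence} controls the class of $\varphi$ only after composition with $\iota$. The next lemma shows that this is enough.

\begin{lemma}\label{lem:phantom}
Let $A,B,E\in\fS$. Let $\varphi\colon A\to B$ be a morphism and let $\kappa\in\KC(A,B)$ satisfy $\iota_*[\varphi]=\iota_*\kappa$. If $\chi,\chi'\colon B\to E_\infty$ are morphisms with $q\chi=q\chi'$, then
\[
[\chi\varphi,\chi'\varphi]=\kappa\otimes[\chi,\chi']\quad\text{in }\KC(A,J_E).
\]
\end{lemma}

\begin{proof}
Choose a small $S\subset B_\infty$ such that $[\varphi]$ and $\kappa$ agree in $\KC(A,S)$. Represent each element $x$ of each $S_X$ by a sequence $(x_k)$ with $\|x_k\|\leq\|x\|$, chosen to be constant if $x\in B_X$. The maps $x\mapsto\chi(x_k)$ and $x\mapsto\chi'(x_k)$ extend $\chi$ and $\chi'$, and agree modulo $J_E$. As $k\to\infty$, they satisfy the relations defining a morphism asymptotically. Apply the $\varepsilon$-test on countable dense subsets. This gives morphisms $\hat\chi,\hat\chi'\colon S\to E_\infty$ that extend $\chi,\chi'$ and agree modulo $J_E$. Thus $[\chi,\chi']$ is the restriction of a class in $\KC(S,J_E)$, and the lemma follows.
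\end{proof}

The following is an equivariant form of the KK-rigidity theorem of \cite{Sc24}. For groups, compare \cite[Theorem 5.9]{Ga26}.

\begin{theorem}\label{thm:rigidity}
Let $A,B\in\fS$. Let $\varphi\colon A\to B$ and $\psi_0\colon B\to A$ be unital morphisms that induce mutually inverse maps on traces. Suppose that $\iota_*[\varphi]=\iota_*\kappa$ for an invertible $\kappa\in\KC(A,B)$. Then $\varphi\approx\Phi$ for some cocycle conjugacy $\Phi$.
\end{theorem}

\begin{proof}
\emph{Claim 1. Let $E\in\fS$, and let $\chi,\chi'\colon B\to E_\infty$ be unital morphisms with $\chi\varphi\sim\chi'\varphi$. Then $\chi\sim\chi'$.}

We may assume $\chi\varphi=\chi'\varphi$. Since $T(\varphi)$ is injective, $q\chi$ and $q\chi'$ agree on traces. By Proposition \ref{prop:tracial}(i), $q\chi=\Ad(\bar u)q\chi'$ for a unitary $\bar u$. This unitary $\cC$-commutes with $q\chi\varphi(A)$. By Proposition \ref{prop:tracial}(ii), it lifts to a unitary $u$ that $\cC$-commutes with $\chi\varphi(A)$. After replacing $\chi'$ by $\Ad(u)\chi'$, we have both $\chi\varphi=\chi'\varphi$ and $q\chi=q\chi'$.

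By Lemma \ref{lem:phantom}, $\kappa\otimes[\chi,\chi']=0$, and so $[\chi,\chi']=0$. Theorem \ref{thm:lifts}(i) gives $\chi\oplus0\sim\chi'\oplus0$ in $M_2(E_\infty)$. The implementing unitary commutes with $1\oplus0$, and the claim follows.

\emph{Claim 2. There is a unital morphism $\psi\colon B\to A_\infty$ with $\psi\varphi=\iota$.}

By Proposition \ref{prop:tracial}(i), $q\iota\psi_0\varphi\sim q\iota$. Unitaries of $A^\infty$ lift to $A_\infty$, by \ref{T2}. So some unitary conjugate $\psi_1$ of $\iota\psi_0$ satisfies $q\psi_1\varphi=q\iota$. Regard $\iota$ and $\psi_1$ as morphisms into the upper left corner of $M_2(A_\infty)$. By Theorem \ref{thm:lifts}(ii), there is a lift $\psi\colon B\to M_2(A_\infty)$ of $q\psi_1$ with
\[
[\psi,\psi_1]=\kappa^{-1}\otimes[\iota,\psi_1\varphi].
\]
By Lemma \ref{lem:phantom}, $[\psi\varphi,\psi_1\varphi]=[\iota,\psi_1\varphi]$, so $[\psi\varphi,\iota]=0$. By Theorem \ref{thm:lifts}(i), we may conjugate $\psi$ so that $\psi\varphi=\iota$. Then $\psi(1)=1\oplus0$, which proves the claim.

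For every reindexing we have $r^*\psi\varphi=\psi\varphi$, and hence $r^*\psi\sim\psi$ by Claim 1. By Lemma \ref{lem:reindex}, $\psi\sim\iota\psi'$ for a unital morphism $\psi'\colon B\to A$. Then $\psi'\varphi\approx\id_A$. It follows that $\iota\varphi\psi'\varphi\sim\iota\varphi$ in $B_\infty$. Claim 1 gives $\iota\varphi\psi'\sim\iota$, that is, $\varphi\psi'\approx\id_B$. Now apply Theorem \ref{thm:intertwining}.
\end{proof}

We can now prove Theorem \ref{thmA}, together with a version that does not need the UCT.

\begin{theorem}\label{thm:main}
Let $A,B\in\fS$, and let $(\kappa,\gamma)$ be a $\KC T$-equivalence from $A$ to $B$. Suppose that one of the following holds:
\begin{enumerate}
\item $A$ and $B$ satisfy the UCT;
\item there is a $*$-isomorphism $\vartheta\colon A\to B$ with $T(\vartheta)=\gamma$ whose KK-class is the one underlying $\kappa$.
\end{enumerate}
Then there is a cocycle conjugacy $\Phi\colon A\to B$ with $K_*(\Phi)=\kappa_*$ and $T(\Phi)=\gamma$.
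\end{theorem}

\begin{proof}
In case (i), the classification theorem \cite{CGSTW} gives a $*$-isomorphism $\vartheta\colon A\to B$ with $K_*(\vartheta)=\kappa_*$ and $T(\vartheta)=\gamma$. The groups $K_*(B\otimes\cQ)$ are divisible, so by the UCT an element of $\KK(A,B\otimes\cQ)$ is determined by its action on K-theory. Thus in both cases $\vartheta$ and $\kappa$ agree in $\KK(A,B\otimes\cQ)$. Likewise $\vartheta^{-1}$ and $\kappa^{-1}$ agree in $\KK(B,A\otimes\cQ)$.

Apply Theorem \ref{thm:existence} to $(\kappa,\vartheta)$ and to $(\kappa^{-1},\vartheta^{-1})$. The resulting morphisms $\varphi$ and $\psi_0$ satisfy the hypotheses of Theorem \ref{thm:rigidity}. So $\varphi\approx\Phi$ for a cocycle conjugacy $\Phi$. We have $T(\Phi)=T(\varphi)=\gamma$. Since $K_*(\iota)$ is injective, $K_*(\Phi)=K_*(\varphi)=\kappa_*$.
\end{proof}

Conversely, every cocycle conjugacy $\Phi$ gives a $\KC T$-equivalence $([\Phi],T(\Phi))$. This completes the proof of Theorem \ref{thmA}.

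\subsection{$G$-kernels}

A $G$-kernel on a unital simple C$^*$-algebra $A$ lifts to an anomalous action $(\alpha,\mathfrak u)$. If its anomaly is $\omega\in Z^3(G,\bT)$, it defines an action of $\Hilb(G,\omega)$, and the two notions of cocycle conjugacy agree \cite[Section 1.2]{GPS26}. The bimodule of $g$ is $A$ with one side twisted by $\alpha_g$. Taking the polar decomposition of a central vector shows that strong outerness has its usual meaning: for $g\neq1$ and every $\alpha_g$-invariant $\tau\in T(A)$, the extension of $\alpha_g$ to $\pi_\tau(A)''$ is outer.

\begin{proof}[Proof of Corollary \ref{corB}]
Two $G$-kernels are conjugate if and only if they have cocycle conjugate lifts. So the first statement follows from Theorem \ref{thmA}.

For the second, suppose that $\alpha_g=\Ad(v)$ on $\pi_\tau(A)''$ for some $g\neq1$. After passing to a power we may assume that $g$ has prime order $\ell$. Write $\alpha_g^\ell=\Ad(u)$ with $u\in A$. Then $\alpha_g(u)=\zeta u$, where the root of unity $\zeta$ represents the restriction of the obstruction to $\langle g\rangle$; see \cite{Co77,Jo80}. The unitary $u^*v^\ell$ is central, so $v$ commutes with $u$. Hence $\zeta=1$, and the obstruction is trivial on $\langle g\rangle$.
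\end{proof}

\subsection{Inclusions}

Let $A\subset\widetilde A$ be a unital inclusion with $A$ simple and $A'\cap\widetilde A=\bC$. Suppose that it has a conditional expectation of finite Watatani index \cite{Wa90}, which is then unique. The $A$-$A$-correspondence $\widetilde A$ generates a unitary tensor category $\cC$ of correspondences, in which $\widetilde A$ is a Q-system $Q$; see \cite{CHJP22}. The pair $(\cC,Q)$ is the \emph{standard invariant}. The inclusion has \emph{finite depth} if $\cC$ is a fusion category.

We call the inclusion \emph{strongly outer} if the action of $\cC$ on $A$ is strongly outer. If $A$ has a unique trace, this means that passing to the GNS subfactor creates no new intertwiners, so that the standard invariant is unchanged.

\begin{proof}[Proof of Corollary \ref{corC}]
An isomorphism of inclusions preserves the expectations. It therefore identifies the standard invariants and induces a cocycle conjugacy.

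Conversely, identify the standard invariants as in the statement. Theorem \ref{thmA} gives a cocycle conjugacy $\Phi\colon A\to B$. Its component at $Q$ is a linear bijection $\widetilde A=A_Q\to B_Q=\widetilde B$. The product of $\widetilde A$ is $(\xi,\eta)\mapsto m(\xi\otimes1_Q)\eta$, where $m\colon QQ\to Q$ is the multiplication of $Q$. The inclusion of $A$ is given by the unit $1\to Q$. So the bijection is multiplicative and extends $\Phi\colon A\to B$. It preserves inner products, and left multiplication by $x^*$ is the adjoint of left multiplication by $x$. Hence it also preserves the involution.
\end{proof}

\section{Classification by K-theory modules}\label{sec:K}

The fusion ring $\bZ[\cC]$ acts on $K_*(A)$ by tensoring with the bimodules $A_X$, and $\KC$-classes induce module maps. The category $\KC$ is triangulated \cite{AKK24}, with countable coproducts given by $c_0$-sums. We call a $\cC$-algebra \emph{cellular} if it belongs to the localising subcategory generated by $F$. This is an equivariant bootstrap condition, and we do not claim that it is automatic in the examples below.

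\begin{corollary}\label{cor:Ktheory}
Let $A$ and $B$ be finite classifiable C$^*$-algebras with strongly outer, cellular actions of $\cC$. Suppose that $K_*(A)$ has projective dimension at most one over $\bZ[\cC]$. Then every isomorphism between the Elliott invariants of $A$ and $B$ that is $\bZ[\cC]$-linear on K-theory and equivariant on traces is induced by a cocycle conjugacy.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}, it suffices to lift the given module isomorphism to an invertible $\KC$-class. We use the standard argument of \cite{MN10}.

The module $K_0(F)$ is free on $[p]$, and $K_1(F)=0$. By Lemma \ref{lem:adjunction}(ii), the $\KC$-classes out of a countable sum of copies of $F$ and its suspension correspond bijectively to module maps on K-theory. By the Eilenberg swindle, $K_*(A)$ has a resolution of length one by countable free modules. Realise it by a class $P_1\to P_0$ between such sums, and let $L$ be its cone.

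The class $P_0\to A$ that realises the augmentation vanishes on $P_1$. So it factors through a class $L\to A$, which is bijective on K-theory. The cone of $L\to A$ is cellular and is annihilated by $\KC_*(F,\cdot)$, so it is zero. Thus $L\to A$ is invertible. The same resolution resolves $K_*(B)$ through the given isomorphism, and yields an invertible class $L\to B$. Composing the inverse of the first class with the second gives the required lift.
\end{proof}

\begin{remark}
For $\cC=\Hilb(G,\omega)$, the condition on the projective dimension says that $K_*(A)$ is cohomologically trivial \cite[Section VI.8]{Br82}. This is weaker than the complete cohomological triviality forced by the Rokhlin property.

For the Fibonacci category, with fusion rule $XX\cong1\oplus X$, the condition always holds, because $\bZ[\cC]=\bZ[\frac{1+\sqrt5}2]$ is a principal ideal domain. If $A$ has a unique trace, strong outerness is automatic as well. Indeed, the $\cR$-bimodule $L^2(A_X)$ has statistical dimension less than $2$, so it is irreducible, and the fusion rule prevents it from being trivial. Hence cellular Fibonacci actions on monotracial finite classifiable C$^*$-algebras are classified by the Elliott invariant together with the action of $X$ on K-theory.
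\end{remark}

\end{document}
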